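# SMALL ANGLE SCATTERING OF CLUSTER-CLUSTER AGGREGATES: EXPLICIT BOUNDS ON THE FRACTAL DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Upper bounds are proved for the fractal dimension $D$ in diffusion-limited cluster-cluster aggregation of rigid Brownian spheres. For aggregation in a periodic cubic box, in the dilute limit, the radius of gyration of the final $N$-particle aggregate is at least $N^{2/5-o(1)}$ with high probability, so that $D\le5/2$. This holds for arbitrary particle sizes and for any diffusion coefficient that does not increase with the number of particles. For the hierarchical model, a bound on the area under the scattered intensity $I(q)$ gives $D\le\ln2/\ln(4/3)<2.41$. The same model obeys $D<1.56$ in the plane and $D\le d-2+o(1)$ in high dimension $d$. Nothing is assumed about the shapes of the clusters or their size distribution.

**1. Introduction**

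Small angle scattering shows that a silica aerogel consists of fractal clusters of primary particles. Between the inverse cluster size and the inverse particle size the intensity falls as $q^{-D}$. Hasmy et al. [1] reproduced the $I(q)$ curves of base-catalyzed aerogels by simulating diffusion-limited cluster-cluster aggregation (DLCA) [2,3] in a box. They treated particle polydispersity with the hierarchical version of the model [4]. Their simulations give $D\simeq1.7$, close to the accepted value $1.78$. The scaling laws that they use for the gel concentration, $c_g\sim L^{-(3-D)}$, and for the cluster size, $\xi\sim c^{-1/(3-D)}$, both depend on the gap $3-D$.

This gap is well documented numerically [5,6], but analytical results concern simplified models. The ghost model, in which clusters interpenetrate, has $D=\ln4/\ln(3/2)\simeq3.42$ [7], which gives no information in three dimensions. The calculation of Sorensen and Oh [8] restricts the geometry of the collisions. Rigorous work on moving clusters has treated kinetic limits [9] and the appearance of infinite clusters [10]. For particle-cluster aggregation, Kesten [11] bounded $D$ from below, and Dembo and Junge [12] recently excluded a fully packed limit shape. We know of no published proof of an explicit bound $D\le D_*<d$ for DLCA.

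In this paper we obtain such bounds for the Brownian forms of both models used in [1]. The idea is to follow the electrostatic capacity of the clusters. The mean Coulomb interaction of two clusters at the moment they stick can be calculated exactly. It is then bounded by the Brunn–Minkowski inequality for capacity, due to Borell [13] for convex bodies and to Akman [14] for general compact sets. We first treat the hierarchical model. We then turn to the box, where clusters of all sizes collide at rates that depend on their shapes. Finally we consider the plane.

**2. Constraints on Theory**

*2.1. The Models*

There are $N$ spherical particles. Their radii $r_i$ are arbitrary, and the unit of length is chosen so that $r_i\ge1/2$. Clusters are rigid, move by Brownian translation, and stick permanently at first contact.

In the *box model* the particles are placed by random sequential addition in a periodic cube of edge $L$. A cluster $A$ of $n_A$ particles has diffusion coefficient $\kappa_A=\kappa(n_A)$, where $\kappa$ is any positive nonincreasing function. This includes the choice $\kappa(n)=n^{-0.55}$ of [1]. The process ends when one aggregate remains. We take the dilute limit $L\to\infty$ at fixed $N$, and then let $N$ grow.

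In the *hierarchical model*, $N=2^p$. The particles are joined in pairs, the pairs are joined in pairs, and so on for $p$ levels. In each collision one cluster diffuses towards the other from infinity. For the size estimates in this model we assume $r_i\le r_{\max}$, independently of $N$.

We denote by $R_g$ the radius of gyration of the particle centers. The statement $D\le D_*$ means that, for every $\epsilon>0$, the size of the aggregate exceeds $N^{1/D_*-\epsilon}$ with probability tending to one. The size is $R_g$, except in the plane, where we use the diameter.

*2.2. The capacity $C(A)$*

Let $d\ge3$ and let $A$ be a finite union of closed balls. Its capacity, normalized as a length, is defined by

$$C(A)^{2-d}=\min_\mu\iint\frac{\mu(dx)\,\mu(dy)}{|x-y|^{d-2}},\tag{1}$$

where $\mu$ runs over probability measures on $A$. We use the following classical facts [15]. The capacity of a ball is its radius, $C$ increases with the set, and $C^{d-2}$ is subadditive. The minimizer $\omega_A$ is unique. It is the law of the point where a Brownian motion coming from infinity first hits $A$. The potential

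$$\phi_A(z)=C(A)^{d-2}\int\frac{\omega_A(dx)}{|z-x|^{d-2}}$$

is the probability of hitting $A$ from $z$. It is continuous, harmonic outside $A$, and satisfies

$$\phi_A\le1\ \text{ everywhere},\qquad\phi_A=1\ \text{ on }A.\tag{2}$$

Take two clusters $A$ and $B$, each with the mean of its particle centers at the origin. The translate $B+\delta$ meets $A$ exactly when $\delta$ belongs to

$$K=\{x-y:\ x\in A,\ y\in B\},$$

which is again a finite union of balls. Throughout we write $a=C(A)$, $b=C(B)$ and $k=C(K)$. Akman's theorem [14] gives

$$k\ge a+b.\tag{3}$$

For completeness we prove the case needed here, by a maximum principle of the kind introduced by Gabriel [16]. Reflect $B$, so that $K=A+B$. For $\epsilon>0$ put

$$M(s,t)=-\epsilon\ln\left(e^{-s/\epsilon}+e^{-t/\epsilon}\right)\le\min(s,t),\qquad\psi(z)=\phi_K(z)+\epsilon(1+|z|^2)^{1-d/2}.$$

Outside $K$ one has $\Delta\psi<0$. Suppose that $F(x,y)=M(\phi_A(x),\phi_B(y))-\psi(x+y)$ is positive somewhere. The potentials vanish at infinity, so $F$ attains a positive maximum. At this maximum $x\notin A$, since $x\in A$ implies $K\supset x+B$ and hence $\phi_K(x+y)\ge\phi_B(y)$. Similarly $y\notin B$. Also $x+y\notin K$, since $\psi>1$ on $K$.

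Thus $F$ is smooth near the maximum. Let $\lambda$ and $1-\lambda$ be the two partial derivatives of $M$ there. Stationarity gives $\lambda\nabla\phi_A=(1-\lambda)\nabla\phi_B$. A displacement $(\lambda h,(1-\lambda)h)$ therefore changes $\phi_A$ and $\phi_B$ by the same amount to first order. The Hessian of $M$ vanishes in the direction $(1,1)$. Hence the Laplacian of $F$ with respect to $h$ is

$$\lambda^3\Delta\phi_A+(1-\lambda)^3\Delta\phi_B-\Delta\psi>0,$$

which is impossible at a maximum. Letting $\epsilon\to0$ gives $\phi_K(x+y)\ge\min(\phi_A(x),\phi_B(y))$. Taking $x=az$, $y=bz$ and $|z|\to\infty$ proves (3).

*2.3. The collision law*

In the hierarchical model the relative position $\delta$ at contact has law $\omega_K$ by definition. In the dilute box model, the next pair to collide is $\{A,B\}$ with probability

$$p_{AB}=\frac{(\kappa_A+\kappa_B)\,k_{AB}}{\sum_{\text{pairs}}(\kappa_{A'}+\kappa_{B'})\,k_{A'B'}},\tag{4}$$

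and, given the pair, $\delta$ again has law $\omega_K$. This is Smoluchowski's rate law for bodies of general shape. It can be derived as follows.

Consider a fixed number of clusters whose shapes converge, and whose mutual distances diverge, as $L\to\infty$. Let $\tau$ be the first collision time. Let $G_L(z)=1/|z|+O(1/L)$ be the periodic Green function, whose Laplacian is $4\pi/L^3$ away from its pole. For $z$ interior to one of the balls forming $K$, Dynkin's formula gives

$$\langle G_L(\delta_{AB}(\tau)-z)\rangle-G_L(\delta_{AB}(0)-z)=4\pi(\kappa_A+\kappa_B)\langle\tau\rangle/L^3.\tag{5}$$

The left side is bounded, so $\langle\tau\rangle=O(L^3)$.

The relative positions of two distinct pairs form a nondegenerate six-dimensional Brownian motion on a torus. Started at distance $R$ from a fixed bounded set, it reaches that set before time $TL^3$ with probability $O(R^{-4}+TL^{-3})$. This follows by integrating the heat kernel over a neighborhood of the set. Hence, at time $\tau$, all separations except that of the colliding pair diverge in probability.

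Pass to a subsequence on which $4\pi\langle\tau\rangle/L^3\to\lambda$, and on which the law of $\delta_{AB}(\tau)$, restricted to the event that $A$ and $B$ collide, tends to a measure $\pi_{AB}$. By (5), the potential of $\pi_{AB}$ equals $\lambda(\kappa_A+\kappa_B)$ inside each ball of $K$. The same holds on the surface of the ball. Indeed, if $z'$ approaches a surface point $z$ along a radius, then $|\delta-z|\le2|\delta-z'|$ on the support of $\pi_{AB}$, so Fatou's lemma and dominated convergence apply.

Integrating this potential against $\omega_K$ shows that $\pi_{AB}$ has mass $\lambda(\kappa_A+\kappa_B)k$. After normalization its energy is $1/k$, so it equals $\omega_K$. The masses sum to one, which fixes $\lambda$ and gives (4). The remaining clusters are again far apart, so the argument applies to each of the $N-1$ collisions in turn.

Our basic identity now follows from (2). For any two points $x\in A$ and $y\in B$ we have $x-y\in K$. Their distance after sticking therefore satisfies

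$$\left\langle|x-y-\delta|^{2-d}\right\rangle=k^{2-d}.\tag{6}$$

The right side does not depend on the two points.

**3. Results**

*3.1. The hierarchical model*

For a cluster $A$ of volume $V_A$ define

$$\Omega(A)=\int_A\int_A|x-y|^{2-d}\,dx\,dy.$$

In three dimensions the orientation-averaged intensity is the integral of $\sin(q|x-y|)/(q|x-y|)$ over $A\times A$. This is the intensity used for polydisperse particles in [1], and

$$\int_0^\infty I(q)\,dq=\frac\pi2\,\Omega(A).$$

By (6), a collision produces a cluster $A'$ with

$$\langle\Omega(A')\rangle=\Omega(A)+\Omega(B)+2V_AV_B\,k^{2-d}.$$

The uniform measure is admissible in (1), so $V_A^2a^{2-d}\le\Omega(A)$, and similarly for $B$. By (3), $k\ge2\sqrt{ab}$. The last term is therefore at most $2^{3-d}\sqrt{\Omega(A)\Omega(B)}$, and

$$\langle\Omega(A')\rangle\le(1+2^{2-d})\,[\Omega(A)+\Omega(B)].\tag{7}$$

In three dimensions, *a diffusion-limited collision raises the area under $I(q)$ by at most one half on average*, whatever the two clusters. A sphere of radius $r$ contributes $16\pi^3r^5/15$ to this area. Applying (7) at each level gives

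$$\left\langle\int_0^\infty I(q)\,dq\right\rangle\le\frac{16\pi^3}{15}\,N^{\log_2(3/2)}\sum_ir_i^5.\tag{8}$$

By Jensen's inequality, $\Omega/V^2\ge(2R^2)^{1-d/2}$, where $R$ is the radius of gyration of the solid. For bounded particle radii and $N\ge2$, $R$ is at most a constant times $R_g$, and $V$ is of order $N$. Iterating (7) thus gives, for every $d\ge3$,

$$\left\langle R_g^{2-d}\right\rangle\le\text{const}\cdot N^{-(d-2)/D_d},\qquad D_d=\frac{d-2}{1-\log_2(1+2^{2-d})}.\tag{9}$$

By Markov's inequality, the probability that $R_g\le\eta N^{1/D_d}$ is $O(\eta^{d-2})$, uniformly in $N$. Hence $D\le D_d$. One has $D_d=d-2+O(d\,2^{-d})$ for large $d$, and in three dimensions

$$D\le\frac{\ln2}{\ln(4/3)}<2.41.\tag{10}$$

*3.2. The box model*

Our main result is the following. *In the dilute box model, for all $N\ge3$ and $0<\epsilon<1/5$,*

$$\operatorname{Prob}\left(R_g\le\frac{\sqrt\epsilon}{4}\,N^{2/5-3\epsilon}\right)\le\frac2\epsilon\,N^{-\epsilon^2/4},\tag{11}$$

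*for all particle radii and every nonincreasing $\kappa$. In particular $D\le5/2$.*

The difficulty is that a large cluster may gain very little capacity by absorbing a small one. We compare the gain in capacity with the decrease in the entropy of the size distribution. The comparison contains an error term, chosen so that it can be averaged under (4) without knowing that distribution.

Let $C'$ be the capacity of the cluster formed from $A$ and $B$. Use in (1) the measure $\lambda\omega_A+(1-\lambda)\omega_{B+\delta}$. Averaging over $\delta$ with (6) gives

$$\left\langle\frac1{C'}\right\rangle\le\frac{\lambda^2}a+\frac{(1-\lambda)^2}b+\frac{2\lambda(1-\lambda)}k.$$

Put $u=a/k$ and $v=b/k$, so that $u+v\le1$. The minimum over $\lambda$ lies in $[0,1]$ and yields

$$\left\langle\frac1{C'}\right\rangle\le\frac1{\bar C},\qquad\bar C=k\,\frac{u+v-2uv}{1-uv}=a+b\,\frac{(1-u)^2}{1-uv}.\tag{12}$$

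In Section 3.3 we prove the elementary inequality

$$\left(\frac a{\bar C}\right)^{9/4}e^{-v/10}+\left(\frac b{\bar C}\right)^{9/4}e^{-u/10}\le1.\tag{13}$$

Let $f_A=n_A/N$, $f_B=n_B/N$ and $f=f_A+f_B$. The collision lowers the entropy $-\sum_Af_A\ln f_A$ by

$$H=f_A\ln\frac f{f_A}+f_B\ln\frac f{f_B}.$$

Over the whole process, $\sum H=\ln N$. Gibbs' inequality states that $H\le-f_A\ln p_1-f_B\ln p_2$ for positive $p_1,p_2$ with $p_1+p_2\le1$. We apply it to the two terms of (13) and obtain

$$H\le\frac94\,(g+Z)+\frac\ell{10},\tag{14}$$

where

$$g=f_A\ln\frac{C'}a+f_B\ln\frac{C'}b,\qquad Z=f\ln\frac{\bar C}{C'},\qquad\ell=\frac{f_Ab+f_Ba}k.$$

Set $k_0=\frac12N^{2/5-2\epsilon}$. Call a collision *small* if $k\le k_0$, and *close* if $|\delta|\le N^{-\epsilon}k$. We need four estimates.

(i) Follow one particle. The capacity of its cluster starts at $1/2$ or more and never decreases. Just after a small collision it is at most $a+b\le k\le k_0$. The increments of its logarithm in small collisions therefore add up to at most $\ln(2k_0)$. Averaging over the particles gives

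$$\sum_{\text{small}}g\le\left(\tfrac25-2\epsilon\right)\ln N.$$

(ii) Given the colliding pair, (12) and $f\le1$ imply $\langle e^Z\rangle\le1$. Whether a collision is small is decided before $\delta$ is drawn. Successive conditioning therefore shows that $\exp(\sum_{\text{small}}Z)$ has mean at most one. Except with probability $N^{-\epsilon}$,

$$\sum_{\text{small}}Z\le\epsilon\ln N.$$

(iii) Suppose that $m$ clusters remain. For fixed $B$, the numbers $f_A$ and $\kappa_A+\kappa_B$ are oppositely ordered as $A$ varies. Chebyshev's sum inequality and $\sum f_A\le1$ give

$$\sum_{A\ne B}(\kappa_A+\kappa_B)f_A\le\frac1{m-1}\sum_{A\ne B}(\kappa_A+\kappa_B).$$

Multiply by $b$, sum over $B$, and use (3):

$$\sum_{\text{pairs}}(\kappa_A+\kappa_B)\,k\,\ell\le\frac1{m-1}\sum_{\text{pairs}}(\kappa_A+\kappa_B)(a+b)\le\frac1{m-1}\sum_{\text{pairs}}(\kappa_A+\kappa_B)\,k.$$

By (4), the conditional mean of $\ell$ is at most $1/(m-1)$, whatever the clusters present. Since $0\le\ell\le1$, it follows that for $\lambda>0$

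$$\left\langle e^{\lambda\sum\ell}\right\rangle\le\exp\left[(e^\lambda-1)(1+\ln N)\right].$$

Take $\lambda=\epsilon/2$ and use $e^\lambda-1\le\lambda+\lambda^2$. Except with probability $eN^{-\epsilon^2/4}$,

$$\sum\ell\le(1+\epsilon)\ln N.$$

(iv) By (2), $\langle1/|\delta|\rangle\le1/k$. Given the pair, which determines $H$, a collision is thus close with probability at most $N^{-\epsilon}$. The mean of $\sum_{\text{close}}H$ is then at most $N^{-\epsilon}\ln N$. Except with probability $N^{-\epsilon}/\epsilon$,

$$\sum_{\text{close}}H\le\epsilon\ln N.$$

The three exceptional probabilities add up to less than the right side of (11). Outside these events, (14) gives

$$\sum_{\text{small}}H\le\left[\frac94\left(\frac25-\epsilon\right)+\frac{1+\epsilon}{10}\right]\ln N\le(1-2\epsilon)\ln N.$$

The collisions that are neither small nor close therefore account for an entropy of at least $\epsilon\ln N$. Each of them has $|\delta|>N^{-\epsilon}k_0$.

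The parallel axis theorem gives

$$R_g^2=\sum_{\text{collisions}}\frac{f_Af_B}f\,|\delta|^2.$$

Moreover, $H\le(1+\ln N)\min(f_A,f_B)\le2(1+\ln N)f_Af_B/f$. Keeping only the collisions that are neither small nor close, we find

$$R_g^2\ge N^{-2\epsilon}k_0^2\,\frac{\epsilon\ln N}{2(1+\ln N)}>\frac\epsilon{16}\,N^{4/5-6\epsilon}.$$

This proves (11).

*3.3. Proof of inequality (13)*

By symmetry we may assume $t=b/a\le1$.

Suppose first that $t\le1/7$. Then $v=tu\le1/7$, so $e^{-v/10}\le1-0.099\,tu$. By (12), $(\bar C/a)^{9/4}\ge1+\frac94t(1-u)^2$. It is therefore enough that

$$t^{5/4}\le0.099\,u+\tfrac94(1-u)^2.$$

The left side is below $0.088$, and the right side exceeds $0.097$ for every $u$.

Now suppose that $t\ge1/7$. Write $u=s\eta_1$ and $v=s\eta_2$, with $\eta_1+\eta_2=1$ and $0<s\le1$. Then $w=\eta_1\eta_2$ lies in $[7/64,1/4]$. The left side of (13) is

$$J(s)=\left(\frac{1-s^2w}{1-2sw}\right)^{9/4}\left(\eta_1^{9/4}e^{-s\eta_2/10}+\eta_2^{9/4}e^{-s\eta_1/10}\right).$$

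The logarithmic derivative of the first factor is

$$\frac92\,\frac{w(1-s+s^2w)}{(1-s^2w)(1-2sw)}\ge\frac92w^2.$$

In the second factor, the first term makes up a fraction at least $\eta_1$ of the sum. The logarithmic derivative of that factor is thus at least $-w/5$. Since $w>2/45$, $J$ is increasing, and it suffices to take $s=1$.

Put $\theta=\eta_1-\eta_2$ and $X=\theta^2\le9/16$. Let $E$ and $O$ be the even and odd parts of $(1+\theta)^{9/4}$. At $s=1$ the second factor of $J$ equals

$$2^{-5/4}e^{-1/20}\left[E\cosh(\theta/20)+O\sinh(\theta/20)\right].$$

In the binomial series, the odd coefficients are positive and the even ones of order four and higher are negative. Hence $E\le1+45X/32$ and $O\le2^{5/4}\theta$. Also $E\le2^{5/4}$, because $E$ increases on $[0,1]$. The bracket is therefore at most

$$1+\left[\tfrac{45}{32}+2^{5/4}(e^{1/20}-1)\right]X\le1+1.53X.$$

Since $w=(1-X)/4$, we get $J(1)\le e^{-G(X)}$, where

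$$G(X)=\frac94\ln\frac{4(1+X)}{3+X}-\ln(1+1.53X)+\frac1{20}-\ln2,$$

$$G'(X)=\frac{-0.03+0.255X-0.51X^2}{(1+X)(1+X/3)(1+1.53X)}.$$

At the ends of the interval,

$$G(0)\simeq0.64728+0.05-0.69315>0.004,$$

$$G(9/16)\simeq1.26477-0.62091+0.05-0.69315>0.0006.$$

On $[0,1/5]$ one has $G'\ge-0.03+0.15X$, so $G\ge G(0)-0.003>0$. The numerator of $G'$ is concave and is positive at $X=1/5$. The minimum of $G$ on $[1/5,9/16]$ is therefore at an endpoint, where $G>0$. This proves (13).

*3.4. The hierarchical model in the plane*

In the plane we can do better by using dipolar charges. Identify the plane with $\mathbb C$. For a cluster of discs $A$, let

$$\Phi_A(\zeta)=a\zeta+z_A+O(1/\zeta)$$

map $|\zeta|>1$ conformally onto the exterior of $A$. Now $a=C(A)$ is the logarithmic capacity, and $\omega_A$ is the image of the uniform measure on the unit circle. Thus $\delta=\Phi_K(\zeta)$, with $\zeta$ uniform on the circle. For connected sets, (3) is a theorem of Pommerenke [17].

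For $z\in A$, the function $\ln[(\Phi_A(\zeta)-z)/a\zeta]$ is analytic outside the disc and begins with $(z_A-z)/a\zeta$. The Fourier coefficients of its real part give

$$\langle\ln|\Phi_A(\zeta)-z|\rangle=\ln a,\qquad-\langle\bar\zeta\ln|\Phi_A(\zeta)-z|\rangle=\frac{\overline{z-z_A}}{2a}.\tag{15}$$

For a complex measure $\nu$ of total mass zero, define the energy and the dipole moment by

$$W(\nu)=-\iint\ln|x-y|\,\nu(dx)\,\bar\nu(dy),\qquad P(\nu)=\int x\,\nu(dx).$$

The form $W$ is positive definite on such measures. Let $\nu_A$ be the image under $\Phi_A$ of the uniform measure weighted by $\bar\zeta$. Then $P(\nu_A)=a$. By (15), the mutual energy of $\nu_A$ with any such $\nu$ carried by $A$ is $P(\nu)/2a$. In particular $W(\nu_A)=1/2$. The Cauchy–Schwarz inequality gives

$$|P(\nu)|^2\le2\,C(A)^2\,W(\nu),\tag{16}$$

a form of the classical relation between polarizability and capacity [18].

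Choose the origins so that $z_A=z_B=0$, and put $S=a^2+b^2$. On the merged cluster take

$$\nu=a\,\nu_A+b\,\nu_{B+\delta}+\lambda\bar\zeta\,(\omega_{B+\delta}-\omega_A),\qquad\lambda=\frac S{2k}.$$

Its moment is $P=S+\lambda\Phi_K(\zeta)/\zeta$. This is analytic outside the disc, including at infinity, so $\langle\ln|P|\rangle\ge\ln(3S/2)$.

The mean energy follows from (15), applied to $K$ at the points $x-y$. The two dipoles have total self-energy $S/2$, and their mutual energy has mean zero. Neither interacts with the equilibrium measure of its own cluster. Their cross terms with the equilibrium measure of the other cluster have means $\lambda a^2/k$ and $\lambda b^2/k$. Including the energy of the last term of $\nu$, we obtain

$$\langle W\rangle=\frac S2+\frac{\lambda S}k+\lambda^2\ln Y,\qquad Y=\frac{k^2}{ab}\ge4.$$

By (16) and Jensen's inequality,

$$\left\langle\ln\frac{C'^2}{ab}\right\rangle\ge\ln\frac{9/4}{ab/S+(1+\frac12\ln Y)/Y}\ge\ln\frac9{3+\ln2}\equiv2\gamma.\tag{17}$$

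In the last step we used $ab/S\le1/2$ and the fact that $(1+\frac12\ln Y)/Y$ decreases for $Y\ge4$.

The logarithm of the final capacity is $N^{-1}\sum_i\ln r_i+\sum f\ln(C'/\sqrt{ab})$, where the second sum runs over collisions. Each logarithm in that sum lies between $0$ and $\ln(4r_{\max}N)$. Discard the last $\lceil\epsilon p\rceil$ levels. By (17), the conditional means of the remaining terms add up to at least $(p-\lceil\epsilon p\rceil)\gamma$. The deviations from these means form a martingale of variance $O(N^{-\epsilon}\ln^2N)$, since $\sum f^2\le2N^{-\epsilon}$. The diameter exceeds the capacity, so Chebyshev's inequality gives

$$D\le\frac{\ln2}\gamma=\frac{\ln4}{\ln[9/(3+\ln2)]}<1.56.\tag{18}$$

**4. Discussion**

*4.1. Comparison with simulations*

Table I compares the bounds with published numerical estimates [1,4,5].

| Model | $d$ | Bound on $D$ | Numerical estimate |
|---|---|---|---|
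| Box, dilute limit | 3 | 5/2 | 1.7–1.8 |
| Hierarchical | 2 | 1.56 | 1.4 |
| Hierarchical | 3 | 2.41 | 1.8 |
| Hierarchical | 4 | 2.95 | 2.0 |

*Table I. Upper bounds proved here, rounded upwards, and approximate values from earlier simulations.*

The bounds are not expected to be sharp. Equality in (3) requires convex bodies [14], and in three dimensions we have not let the charge on each cluster rearrange. For two equal spheres, (12) multiplies the capacity by $4/3$, while the exact factor is $2\ln2$. No estimate of capacity growth in a single collision, valid for all shapes, can therefore give a bound below $2.12$. In the plane, the factor $e^\gamma\simeq1.561$ is already within one percent of the exact value $\pi/2$ for two equal discs.

*4.2. Effect of polydispersity*

Particle polydispersity was found in [1] to shift the crossover between the fractal and Porod regimes. In (8) it affects only the prefactor, and (11) does not depend on it.

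Polydispersity of the clusters is a separate effect. It moves our bound only from $2.41$ to $2.5$. The mobility law enters the proof only in estimate (iii), and only through the fact that larger clusters do not diffuse faster. The estimates also remain valid if the clusters are reoriented between collisions, since they hold for all shapes.

*4.3. Finite concentration*

Inserted in the scaling laws of Section 1, the bound $3-D\ge1/2$ would give $c_g\lesssim L^{-1/2}$ and $\xi\lesssim c^{-2}$. These two consequences are not proved here. They need control of the process at fixed concentration, where a third cluster can disturb a collision. Our results concern the dilute limit, which defines the exponent of the fractal regime. They assume continuous Brownian motion in place of the unit steps used in [1]. Rotation during the approach, restructuring, and sticking probabilities below one are not covered, because (6) need not hold in those cases.

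**Conclusion**

We have proved explicit upper bounds on the fractal dimension of DLCA aggregates. In three dimensions, $D\le5/2$ for the full dilute kinetics and $D<2.41$ for the hierarchical model. For the latter model we also obtained an explicit bound below $d$ in every dimension $d\ge2$. Proving $D<2$ in three dimensions by this method would require using the irregular shapes that the clusters acquire over several collisions.
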